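# Filter stability with correlated and degenerate noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** An ergodic signal has a stable nonlinear filter when the observation noise is nondegenerate and independent of the signal. If the observation noise also drives the signal, the observations can rule out some transitions of the signal, and this theory no longer applies. We treat this case for diffusions. On a compact manifold, the filter forgets its initial law exponentially fast in total variation as soon as the conditional Hörmander condition holds at one accessible point. For analytic coefficients this condition is also necessary. On noncompact spaces we prove stability under recurrence assumptions, with an exponential rate under a Lyapunov condition, and show by example that ergodicity of the signal is not enough. The proof combines continuity in the rough path lift of the noise, which Crisan, Diehl, Friz and Oberhauser used to construct robust filters, with a connectedness argument.

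## 1. Introduction

Let $M$ be a connected smooth manifold of dimension $d\ge1$, without boundary. Consider a signal $X$ in $M$ and an observation $Y$ in $\mathbb R^n$ satisfying

$$dX_t=A(X_t)\,dt+\sum_{i=1}^m V_i(X_t)\circ dB^i_t+\sum_{k=1}^n Z_k(X_t)\circ dW^k_t,\tag{1}$$

$$dY_t=h(X_t)\,dt+dW_t,\qquad Y_0=0.\tag{2}$$

All coefficients are smooth. The Brownian motions $B,W$ and the initial state $X_0$ are independent. Write $\mathbb P^\mu$ for the law of the system when $X_0$ has law $\mu$, and $\mathcal Y_t$ for the observation filtration. The filter is
$$\pi^\mu_t=\mathbb P^\mu(X_t\in\cdot\mid\mathcal Y_t).$$
In practice $\mu$ is unknown, and the filter is started from a guess $\nu$. The *stability problem* asks whether

$$\mathbb E^\mu\|\pi^\mu_t-\pi^\nu_t\|\longrightarrow0\qquad(t\to\infty),\tag{3}$$

where $\|\cdot\|$ is the total variation distance.

Whether the filter inherits the ergodicity of the signal is a question going back to Blackwell [5] and Kunita [16]. In general it does not. Kaijser [13] gave a finite-state counterexample, and Baxendale, Chigansky and Liptser [2] found a gap in Kunita's argument. The finite-state problem was solved in [6].

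Van Handel [20] proved stability for ergodic signals under nondegenerate independent observation noise, which here means $Z_k=0$. Tong and van Handel [19] extended this to Markov pairs whose transition law has a strictly positive density with respect to a product of kernels. Exponential rates are known for elliptic signals on compact manifolds [1], under local two-sided bounds on the transition kernel [9], and under a conditional Poincaré inequality [14]. A recent overview can be found in the introduction of [12].

The positivity hypotheses of [19, 20] say that the observation reweights the transitions of the signal but excludes none. To see what correlation changes, substitute (2) into (1):

$$dX_t=V_0(X_t)\,dt+\sum_iV_i(X_t)\circ dB^i_t+\sum_kZ_k(X_t)\circ dY^k_t,\qquad V_0=A-\sum_kh^kZ_k.\tag{4}$$

We call (4), driven by a Brownian motion $(Y,B)$, the *reference equation*. If the $V_i$ span every tangent space, then $B$ can take the signal anywhere, whatever $Y$ does, and positivity is retained. Otherwise it can fail.

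**Example 1.** On the torus $(\mathbb R/2\pi\mathbb Z)^2$ let $h=0$ and
$$dX^1=dB,\qquad dX^2=\big(\sin 2X^2+\tfrac12\cos X^1\big)\,dt+dY.$$
The signal is elliptic. While $|Y|\le1/10$, the process $X^2-Y$ can leave neither $[\pi/4,3\pi/4]$ nor the translate of this interval by $\pi$. Hence, for every $t$, the filters started from $X^2_0=\pi/2$ and from $X_0^2=3\pi/2$ are mutually singular at time $t$ with positive probability.

To our knowledge, no general stability theorem covers nonlinear diffusions of this kind, and they are the subject of this paper. Let $\mathcal I$ be the linear span of $V_1,\dots,V_m$ and of all brackets
$$[F_1,[F_2,\dots,[F_r,V_i]\dots]],\qquad i\ge1,\quad F_j\in\{V_0,V_1,\dots,V_m,Z_1,\dots,Z_n\}.$$
The condition $\mathcal I(x)=T_xM$ is the conditional Hörmander condition of Bismut and Michel [4].

Our main result (Theorems 3 and 4) is that, for compact $M$, this condition at one accessible point makes (3) hold exponentially fast, uniformly in $\mu$ and $\nu$. For analytic models the condition is necessary, so the problem of stability for all priors is settled completely in that class. Noncompact $M$ is covered under recurrence assumptions.

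The main tool comes from Crisan, Diehl, Friz and Oberhauser [7]. They showed that, on a fixed time interval, the filter is a continuous function of the observation enhanced by its Lévy area, although it need not be continuous in the uniform topology. They did not consider long-time behaviour. We use this idea, applied to the lift of the pair $(Y,B)$, in the first of three steps.

*Step 1.* We find one Lipschitz observation path along which $B$ can steer the signal in every direction. This path has probability zero. Rough path continuity extends the property to an open set of rough paths, which has positive probability.

*Step 2.* We deduce that nearby starting points are eventually indistinguishable, even to someone who sees both the observation path and the current state. This is an equivalence relation whose classes are essentially open in a connected set, so there is only one class. Connectedness is what separates diffusions from Kaijser's chain.

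*Step 3.* We turn the resulting coupling into stability by a variance inequality.

Section 2 fixes notation. Section 3 states the coupling theorem, which is the outcome of Steps 1 and 2. Section 4 contains the main results and carries out Step 3. The coupling theorem is proved in Section 5.

## 2. Nomenclature

For probability measures, $\|p-p'\|=\sup_E|p(E)-p'(E)|$. Thus $p\wedge p'$ has mass $1-\|p-p'\|$. We fix a smooth positive measure $\mathrm{vol}$ on $M$.

The symbols $\mathbb P,\mathbb E$ refer to (1)–(2), and $\bar{\mathbb P},\bar{\mathbb E}$ to the reference equation. The transition kernels of $X$ are $P_t$ and $\bar P_t$. The laws of $(Y|_{[0,t]},X_t)$ started from $x$ are $Q_t(x)$ and $\bar Q_t(x)$. We write $P^\eta_t(x)$ for a jointly measurable version of the law of $X_t$ given $Y=\eta$ under $\bar{\mathbb P}^x$.

If neither equation explodes, Girsanov's theorem shows that $\mathbb P^x$ and $\bar{\mathbb P}^x$ are equivalent on $[0,t]$, with density
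$$L_t=\exp\Big(\int_0^th(X_s)\cdot dY_s-\frac12\int_0^t|h(X_s)|^2ds\Big).$$
In particular, every filter $\pi^\nu_t$ is defined $\mathbb P^\mu$-almost surely.

A *control* is a Lipschitz path $w$ in $\mathbb R^{n+m}$, substituted for $(Y,B)$ in (4). Let $\mathcal C_T$ be the closure of the lifted controls on $[0,T]$ in the $2/5$-Hölder rough path metric. We use three facts from [10, Chapters 10, 11, 13 and 17]. They pass to manifolds by embedding and cutting off the vector fields.

**(R1)** An equation with smooth vector fields driven by $\mathbf w\in\mathcal C_T$ has a unique local solution $\Phi^{\mathbf w}_t(x)$, forwards and backwards in time. The set of $(x,\mathbf w)$ for which it exists on $[0,T]$ is open. There the solution path and its $x$-derivative are continuous in $(x,\mathbf w)$, and $\Phi^{\mathbf w}_t$ is a diffeomorphism onto its image.

**(R2)** The solution driven by the Stratonovich lift $\mathbf W$ of the Brownian motion $(Y,B)$ is almost surely the Stratonovich solution.

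**(R3)** The law of $\mathbf W$ charges every nonempty open subset of $\mathcal C_T$.

Suppose the reference equation does not explode. By (R1) and Fatou's lemma, $\bar P_t(x,G)$ is lower semicontinuous in $x$ and in $t$ for open $G$. The same reasoning, with Dini's theorem, gives *confinement*: solutions starting in a compact set stay in a larger compact set up to a given time, with probability uniformly as close to one as we wish.

## 3. Coupling with a common observation path

We use two assumptions.

**(a1)** Neither (1) nor the reference equation explodes, from any starting point, and the reference equation has an invariant probability measure $\bar\pi$.

**(a2)** There is a point $x_*$ with $\mathcal I(x_*)=T_{x_*}M$ which is *accessible*: for every $x\in M$ and every neighbourhood $G$ of $x_*$, we have $P_t(x,G)>0$ for some $t$.

Assumption (a1) is automatic for compact $M$. Under (a1), accessibility is the same for $P_t$ and $\bar P_t$. If $P_t(x,\cdot)$ converges to the same law for all $x$, every point of the support of that law is accessible.

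**Theorem 2.** *Assume* (a1) *and* (a2). *For every compact $K\subset M$ there are $T>0$ and $\alpha\in(0,1)$ such that*
$$\|Q_t(x)-Q_t(x')\|\le1-\alpha\qquad\text{for all }x,x'\in K,\ t\ge T.$$

In other words, signals started at $x$ and $x'$ can be coupled so that, with probability at least $\alpha$, they meet and produce the same observation path. The proof is given in Section 5.

## 4. Assumptions and main results

Let $\mathcal L$ be the generator of the signal. For exponential rates we add the usual drift condition.

**(A)** There are $\gamma>0$, $b\ge1$ and a $C^2$ function $\mathcal V\ge0$ with compact sublevel sets such that $\mathcal L\mathcal V\le-\gamma\mathcal V+\gamma b$.

For example, (a1) and (A) hold on $\mathbb R^d$ if $V_i,Z_k,h$ are bounded with bounded first derivatives and $x\cdot A(x)\le C-c|x|^2$. Indeed, $|x|^2$ is then a Lyapunov function for both equations.

**Theorem 3.** *Assume* (a1) *and* (a2), *and let $\mu\ll\nu$.*

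(i) *If the family $(\nu P_t)_{t\ge0}$ is tight, then* (3) *holds.*

(ii) *Under* (A) *there are $C,c>0$, depending only on the model and on $\mathcal V,\gamma,b$, such that*
$$\mathbb E^\mu\|\pi^\mu_t-\pi^\nu_t\|\le C\,\Big\|\frac{d\mu}{d\nu}\Big\|_\infty\big(1+\nu(\mathcal V)\big)\,e^{-ct}.$$

The proof follows the decay of a variance, as in [14]. Its first inequality is Le Cam's two-point argument; compare the contraction estimates in [8]. The weight $1+\beta\mathcal V$ is borrowed from Hairer and Mattingly [11].

*Proof.* We work under $\mathbb P^\nu$ and write $\pi_t=\pi_t^\nu$ and $f=d\mu/d\nu$. Set
$$\mathcal G_t=\mathcal Y_t\vee\sigma(X_t),\qquad g_t=\mathbb E[f(X_0)\mid\mathcal G_t],\qquad m_t=\mathbb E[f(X_0)\mid\mathcal Y_t].$$
We regard $g_t$ as a $\mathcal Y_t$-measurable function on $M$ evaluated at $X_t$, so that $m_t=\pi_t(g_t)$. Bayes' formula gives $m_t\pi^\mu_t=g_t\pi_t$, and hence

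$$\mathbb E^\mu\|\pi^\mu_t-\pi^\nu_t\|=\tfrac12\,\mathbb E|g_t-m_t|.\tag{5}$$

Given $\mathcal G_t$, the future of the signal and of the observation increments is independent of $X_0$. Therefore

$$g_{t+s}=\mathbb E[g_t\mid\mathcal G_{t+s}].\tag{6}$$

Let $f$ be bounded, and let $K,T,\alpha$ be as in Theorem 2. We claim that

$$\mathbb E\big[(g_t-g_{t+T})^2\mid\mathcal Y_t\big]\ge\frac\alpha2\,\inf_{a\in\mathbb R}\pi_t\big((g_t-a)^2\,1_K\big).\tag{7}$$

Condition on $\mathcal Y_t$. Then $g_{t+T}$ is a function $\psi$ of $X_{t+T}$ and the observation increments on $[t,t+T]$. Given $X_t=x$, this pair has law $Q_T(x)$. Put $\epsilon(x)=\int(g_t(x)-\psi)^2\,dQ_T(x)$, so that the left side of (7) equals $\pi_t(\epsilon)$. For $x,x'\in K$, integration against $Q_T(x)\wedge Q_T(x')$ gives
$$\epsilon(x)+\epsilon(x')\ge\frac\alpha2\,\big(g_t(x)-g_t(x')\big)^2.$$
Integrating both variables against the normalized restriction of $\pi_t$ to $K$ proves (7). If $\pi_t(K)=0$, the claim is trivial.

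(i) The right side of (5) is Lipschitz in $f\in L^1(\nu)$, uniformly in $t$. We may therefore assume $0\le f\le N$. Given $\varepsilon>0$, choose $K$ with $\nu P_t(K^c)\le\varepsilon$ for all $t$.

By (6), $\mathbb Eg_t^2$ is nonincreasing, and
$$\mathbb E(g_t-g_{t+T})^2=\mathbb Eg_t^2-\mathbb Eg_{t+T}^2\longrightarrow0.$$
The infimum in (7) is attained in $[0,N]$, so it is at least $\pi_t((g_t-m_t)^2)-N^2\pi_t(K^c)$. Hence $\limsup_t\mathbb E(g_t-m_t)^2\le N^2\varepsilon$, and (i) follows from (5).

(ii) We may assume that $f$ is bounded and $\nu(\mathcal V)<\infty$. Let $R=640b$ and $K=\{\mathcal V\le R\}$. Take $T,\alpha$ from Theorem 2, increasing $T$ so that $P_T\mathcal V\le\mathcal V/2+b$. Put $\beta=\alpha/(8R)$ and
$$u_t=\inf_{a}\pi_t\big((g_t-a)^2(1+\beta\mathcal V)\big),\qquad q_t=\pi_t(\mathcal V).$$
Let $a_t$ be the minimizer and $\tilde g=g_t-a_t$. Then $\pi_t(\tilde g\,(1+\beta\mathcal V))=0$.

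Bound $u_{t+T}$ by using the constant $a_t$. Apply (6) through orthogonality for the unweighted part and through Jensen's inequality for the weighted part. With (7), this gives

$$\mathbb E[u_{t+T}\mid\mathcal Y_t]\le(1+\beta b)\,u_t-\frac\beta2\,\pi_t(\tilde g^2\mathcal V)-\frac\alpha2\,J,\tag{8}$$

where $J=\inf_a\pi_t((\tilde g-a)^21_K)\ge0$. We also have

$$\mathbb E[1+\beta q_{t+T}\mid\mathcal Y_t]\le1+\beta q_t-\beta\,(q_t/2-b).\tag{9}$$

Thus each of $u_t$ and $1+\beta q_t$ grows by a factor at most $1+\beta b$ in conditional mean. We show that one of them always contracts by the factor $1-2\beta b$.

*Case $q_t>10b$.* The function $(q/2-b)/(1+\beta q)$ is increasing in $q$, and is at least $2b$ at $q=10b$. So the right side of (9) is at most $(1-2\beta b)(1+\beta q_t)$.

*Case $q_t\le10b=R/64$.* Now $\pi_t(K)\ge1/2$. Put
$$S_1=\pi_t(\tilde g^21_K),\qquad S_2=\pi_t(\tilde g^2\mathcal V1_{K^c}).$$
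On $K^c$ we have $1+\beta\mathcal V\le2\mathcal V/R$. The identity $\pi_t(\tilde g(1+\beta\mathcal V))=0$ and the Cauchy–Schwarz inequality give
$$|\pi_t(\tilde g1_K)|\le\beta R\sqrt{S_1}+\frac2R\sqrt{S_2\,q_t}.$$
It follows that
$$J=S_1-\frac{\pi_t(\tilde g1_K)^2}{\pi_t(K)}\ge\frac{S_1}2-\frac{S_2}{4R}.$$
Since $\alpha/2\ge\beta R$ and $u_t\le2(S_1+S_2/R)$, the right side of (8) is at most
$$(1+\beta b)u_t-\frac{\beta S_2}4-\frac{\beta RS_1}2\le\Big(1+\beta b-\frac{\beta R}8\Big)u_t\le(1-2\beta b)u_t.$$

Let $\Psi_t=(u_t(1+\beta q_t))^{1/2}$. In both cases the conditional Cauchy–Schwarz inequality yields
$$\mathbb E[\Psi_{t+T}\mid\mathcal Y_t]\le(1-\beta b)^{1/2}\,\Psi_t.$$
Moreover $\Psi_0\le\|f\|_\infty(1+\nu(\mathcal V))$ and $\pi_t(|g_t-m_t|)\le\Psi_t$. By (5), this proves (ii) at the times $jT$.

For $t\ge s=jT$, the variables $g_t-m_s$ and $m_t-m_s$ are both conditional expectations of $g_s-m_s$. Hence $\mathbb E|g_t-m_t|\le2\,\mathbb E|g_s-m_s|$, which covers the remaining times. ∎

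On a compact manifold, no relation between the two priors is needed.

**Theorem 4.** *Let $M$ be compact. Under* (a2) *there are $C,c>0$ such that*

$$\sup_{\mu,\nu}\ \mathbb E^\mu\|\pi^\mu_t-\pi^\nu_t\|\le Ce^{-ct}\qquad(t\ge0).\tag{10}$$

*If $M$ and the coefficients are real analytic, the following are equivalent: assumption* (a2); *the estimate* (10); *the convergence* (3) *for all $\mu,\nu$.*

*Proof.* Assume (a2). Condition (A) holds with $\mathcal V=0$. Put $\rho=(\mu+\nu)/2$. Theorem 3(ii) bounds both $\mathbb E^\mu\|\pi^\mu_t-\pi^\rho_t\|$ and $\mathbb E^\nu\|\pi^\nu_t-\pi^\rho_t\|$ by $Ce^{-ct}$. We must transfer the second bound to $\mathbb P^\mu$.

Apply Theorem 2 with $K=M$. The law of the whole path $Y$ under $\mathbb P^x$ is the image of $Q_T(x)$ under a Markov kernel. So any two priors give laws of $Y$ at distance at most $1-\alpha$.

Let $\Lambda_s$ be the density of $\mathbb P^\nu$ with respect to $\mathbb P^\mu$ on $\mathcal Y_s$. It is a ratio of positive martingales of a Brownian filtration, so it is continuous, and $\Lambda_0=1$. Fix $t$ and put
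$$\vartheta=\alpha/2,\qquad\tau_j=\inf\{s:\Lambda_s\le\vartheta^j\},\qquad E_j=\{\tau_j\le t\}.$$
On $E_j$, let $p$ and $p'$ be the conditional probabilities of $E_{j+1}$ given $\mathcal Y_{\tau_j}$, under $\mathbb P^\mu$ and $\mathbb P^\nu$ respectively. Optional stopping gives $p'=\vartheta p$.

By the strong Markov property, under either measure the observation increments after $\tau_j$ are conditionally distributed as the observation for some prior. Hence $p-p'\le1-\alpha$. It follows that $p\le\sigma:=(1-\alpha)/(1-\vartheta)<1$, and so $\mathbb P^\mu(E_j)\le\sigma^j$.

Outside $E_j$ we have $\Lambda_t>\vartheta^j$. Therefore
$$\mathbb E^\mu\|\pi^\nu_t-\pi^\rho_t\|\le\sigma^j+\vartheta^{-j}Ce^{-ct}.$$
Taking $j$ to be the integer part of a small multiple of $t$ proves (10).

Conversely, assume (3) for all $\mu,\nu$. If the signal had more than one invariant law, it would have two mutually singular ones, and their filters would remain mutually singular. So the invariant law is unique. The time averages of $P_t(x,\cdot)$ then converge weakly to it for every $x$, and each point of its support is accessible. It remains to show that $\mathcal I$ has full rank everywhere.

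Suppose that $\dim\mathcal I(x)=k<d$. The space $\mathcal I$ is a Lie algebra of analytic vector fields. By Nagano's theorem [17], $M$ is partitioned into maximal connected integral manifolds of $\mathcal I$, which we call leaves.

Let $F\in\{V_0,Z_1,\dots,Z_n\}$ and $I\in\mathcal I$. The vector $((e^{sF})^*I)(y)$ is analytic in $s$, and all its Taylor coefficients lie in $\mathcal I(y)$. Hence the flow of $F$ permutes the leaves.

Let $\hat X$ solve (4) from $x$ with $B$ replaced by $0$. The pair $(X,\hat X)$ solves an equation on $M\times M$ with vector fields $(V_0,V_0)$, $(Z_l,Z_l)$ and $(V_i,0)$. The orbits of this family are immersed submanifolds to which the fields are tangent [18]. By (R1), from any time the rough equation can be solved inside the current orbit, briefly forwards and backwards. Uniqueness shows that the orbit containing $(X_t,\hat X_t)$ is locally constant in $t$, hence constant.

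The orbit of $(x,x)$ consists of pairs lying on a common $k$-dimensional leaf. Since $\hat X_t$ is $\mathcal Y_t$-measurable, $\pi_t^{\delta_x}$ is carried by the leaf through $\hat X_t$, which has volume zero. On the other hand, $\nu\ll\mathrm{vol}$ implies $\pi^\nu_t\ll\mathrm{vol}$, because the flow consists of diffeomorphisms. The two filters are mutually singular for all $t$, contradicting (3). ∎

In Example 1, $\mathcal I$ contains $\partial_1$, $\sin x^1\,\partial_2$ and $\cos x^1\,\partial_2$, and every point is accessible. So that filter is exponentially stable.

**Remark 5.** The estimate (10) has two consequences.

First, conditioning on $\mathcal Y_{t-\ell}$ shows that a filter started from any fixed $\nu$ at time $t-\ell$ is within $Ce^{-c\ell}$ of $\pi^\mu_t$ in mean. Thus the robust filter of [7], applied on a window of fixed length, approximates the optimal filter uniformly in time.

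Second, the filter has at most one stationary law $\mathfrak m$. Indeed, the barycentre of $\mathfrak m$ is the invariant law $\pi$ of the signal, whose uniqueness was derived above without analyticity. Then (10) gives $\int F\,d\mathfrak m=\lim_t\mathbb E^\pi F(\pi^\nu_t)$ for every Lipschitz function $F$ of finitely many integrals of continuous functions.

Without an assumption on the reference equation, Theorem 3 is false, even for a geometrically ergodic elliptic signal.

**Example 6.** Let $M=\{\zeta\in\mathbb C:|\zeta|>1\}\times\mathbb R/2\pi\mathbb Z$, with points $(\zeta,v)$. Use $\xi=\zeta^2$ as a local coordinate. With $W$ a planar Brownian motion, let
$$d\xi=\big(-\xi+\tfrac12e^{iv}+h\big)\,dt+dW,\qquad dv=dB,\qquad h=\frac{2\xi}{|\xi|(|\xi|-1)}.$$
With $s=|\xi|-1$, direct computation gives
$$\mathcal L(s^{-1})\le-s^{-3}+2s^{-2}+s^{-1},\qquad\mathcal L|\xi|^2\le-2|\xi|^2+|\xi|+6+4s^{-1}.$$
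So (A) holds with $\mathcal V=|\xi|^2+s^{-1}$, and the elliptic signal is geometrically ergodic. Equation (4) reads $d\xi=(-\xi+\frac12e^{iv})\,dt+dY$. The brackets of $\partial_v$ with its drift span the $\xi$-plane, so (a2) holds at every point.

Let $\mu$ be uniform on a small ball, let $\mu'$ be its image under $\zeta\mapsto-\zeta$, and let $\nu=(\mu+\mu')/2$. The law of $Y$ is the same under $\mu$ and $\mu'$, so $\pi_t^\nu=(\pi_t^\mu+\pi_t^{\mu'})/2$.

Two trajectories starting in the ball with the same $Y$ satisfy $|\xi_t-\xi'_t|\le1$ for all $t$. Since $|\xi_t'|>1$, the ratio $\xi_t/\xi'_t$ stays in the right half-plane. By continuity, $|\arg(\zeta_t/\zeta'_t)|<\pi/4$. Thus $\pi^\mu_t$ and $\pi^{\mu'}_t$ are carried by opposite sectors, and $\|\pi^\mu_t-\pi^\nu_t\|=1/2$ for all $t$.

In this example the reference equation leaves $M$ in finite time. We do not know whether the invariant measure in (a1) can be dispensed with when that equation does not explode.

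## 5. Proof of Theorem 2

For a control $w$ on $[0,T]$ whose trajectory from $x_*$ exists, put
$$E(w)=\operatorname{span}\big\{(d\Phi^w_t(x_*))^{-1}V_i(\Phi^w_t(x_*)):\ t\le T,\ 1\le i\le m\big\}.$$
Call $w$ *regular* if $E(w)=T_{x_*}M$. Let $\mathcal R$ be the set of endpoints $\Phi_T^w(x_*)$ of regular controls, of any duration. A continuation of a regular control is regular, so no controlled trajectory leaves $\mathcal R$.

Next define
$$D_t(x,x')=\|\bar Q_t(x)-\bar Q_t(x')\|,\qquad D=\lim_{t\to\infty}D_t.$$
The limit exists because $\bar Q_{t+s}(x)$ is the image of $\bar Q_t(x)$ under a Markov kernel. The functions $D_t$ and $D$ are measurable pseudometrics bounded by $1$. The relation $D=0$ is an analogue of the relation of stable pairs for synchronizing automata [21].

If $\Gamma^\eta$ is a measurable family of couplings of $P^\eta_t(x)$ and $P^\eta_t(x')$, the Markov property and convexity give

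$$D_{t+s}(x,x')\le\bar{\mathbb E}\,\Gamma^Y(D_s),\qquad D(x,x')\le\bar{\mathbb E}\,\Gamma^Y(D).\tag{11}$$

The product coupling corresponds to the *two-point motion* $(X,X')$. This is the Markov process formed by two solutions of the reference equation with the same $Y$ and independent copies of $B$.

We first prove the theorem from Lemmas 7–10, which follow.

*Proof of Theorem 2.* By Lemma 10, each $z\in\mathcal R$ has an open neighbourhood $O_z\subset\mathcal R$ with $D=0$ almost everywhere on $O_z\times O_z$. Choose $y_z\in O_z$ such that $D(y_z,\cdot)=0$ almost everywhere on $O_z$.

If $O_z$ meets $O_{z'}$, the triangle inequality gives $D(y_z,y_{z'})=0$. By Lemma 7, $\mathcal R$ is connected. Passing to a countable subcover, we find a point $y_*$ with $D(y_*,\cdot)=0$ almost everywhere on $\mathcal R$.

Put $r_s=D_s(y_*,\cdot)$, and let $\lambda$ be the measure of Lemma 9. By Lemma 7 and dominated convergence,

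$$\lim_{s\to\infty}\lambda\bar P_t(r_s)=0\qquad\text{for every }t\ge0.\tag{12}$$

Fix a compact $K$. Lemma 9 and confinement provide times $t,t'$, constants $c,c'\in(0,1]$ and a compact $K'$ such that
$$\bar P_t(x,\cdot)\ge c\lambda\quad\text{and}\quad\bar P_t(x,K')\ge1-c/2\qquad(x\in K),$$
$$\bar P_{t'}(y,\cdot)\ge c'\lambda\qquad(y\in K').$$
Start the two-point motion from $x,x'\in K$. Let $\varphi$ be the density of $c\lambda$ with respect to $\bar P_t(x,\cdot)$. For $y\in K'$, let $\varphi'(y,\cdot)$ be the density of $c'\lambda$ with respect to $\bar P_{t'}(y,\cdot)$, chosen jointly measurable. Set $\varphi'(y,\cdot)=0$ for $y\notin K'$. The variable
$$H=\varphi(X_t)\,\varphi'(X'_t,X'_{t+t'})$$
takes values in $[0,1]$. The Markov property gives
$$\bar{\mathbb E}H=c'\,\bar{\mathbb E}[\varphi(X_t)1_{K'}(X'_t)]\ge cc'/2,$$
$$\bar{\mathbb E}[Hr_s(X_{t+t'})]\le\lambda\bar P_{t'}(r_s),\qquad\bar{\mathbb E}[Hr_s(X'_{t+t'})]\le\lambda(r_s).$$
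By (11) and the triangle inequality,
$$1-D_{t+t'+s}(x,x')\ge\bar{\mathbb E}\big[H\,\big(1-D_s(X_{t+t'},X'_{t+t'})\big)\big]\ge\frac{cc'}2-\lambda\bar P_{t'}(r_s)-\lambda(r_s).$$
By (12), we can fix $s$, independently of $x,x'$, so that the right side is at least $a:=cc'/4$. Let $T=t+t'+s$.

It remains to change measure. By confinement and local boundedness of $h$, there is $\delta\in(0,1)$ with $\bar{\mathbb P}^x(L_T<\delta)\le a/4$ for all $x\in K$. Let $Q'(x)$ be the part of $\bar Q_T(x)$ coming from the event $\{L_T\ge\delta\}$. Then $Q_T(x)\ge\delta Q'(x)$, and $Q'(x)\wedge Q'(x')$ has mass at least $a/2$.

The theorem follows at time $T$ with $\alpha=\delta a/2$. It follows at later times because $\|Q_t(x)-Q_t(x')\|$ is nonincreasing in $t$. ∎

The first two lemmas share a construction. Let $w$ be a regular control on $[0,T]$ with endpoint $z$. If its $B$-component is perturbed in a smooth direction $e$, the derivative of the endpoint is
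$$d\Phi^w_T(x_*)\int_0^T\sum_i(d\Phi^w_t(x_*))^{-1}V_i(\Phi^w_t(x_*))\,\dot e^i(t)\,dt.$$
By regularity, we can choose smooth $e_1,\dots,e_d$, vanishing at time $0$, for which these derivatives form a basis of $T_zM$.

For $\xi\in\mathbb R^d$ write $e_\xi=\sum_j\xi_je_j$. Let $F(x,\mathbf w,\xi)$ be the solution at time $T$ of (4), driven by $\mathbf w$, with the extra drift $\sum_i\dot e^i_\xi(t)V_i$. Treating $\xi$ and $t$ as state variables, (R1) shows that $F$ and $\partial_\xi F$ are jointly continuous near $(x_*,w,0)$.

The inverse function theorem with parameters now gives open neighbourhoods $G\ni x_*$, $\mathcal U\ni w$ in $\mathcal C_T$ and $O\ni z$, and a ball $\mathbb B\ni0$, with the following property.

**(F)** For all $(x,\mathbf w)\in G\times\mathcal U$, the map $F(x,\mathbf w,\cdot)$ is a diffeomorphism from $\mathbb B$ onto a set containing $O$, with uniformly bounded Jacobian.

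We take $\mathcal U$ bounded and $O$ relatively compact. We also take $\mathbb B$ so small that the controls $w+(0,e_\xi)$, $\xi\in\mathbb B$, are regular. Then $O\subset\mathcal R$.

**Lemma 7.** *The set $\mathcal R$ is nonempty, open and connected. If $\lambda\ll\mathrm{vol}$ is carried by $\mathcal R$, then so is $\lambda\bar P_t$, and $\lambda\bar P_t\ll\mathrm{vol}$.*

*Proof.* To find a regular control we use a maximal-rank argument in the manner of Krener [15]. The set $U$ where $\mathcal I$ has full rank is open and contains $x_*$. Among controls whose trajectory from $x_*$ stays in $U$, choose $w$ with $\dim E(w)$ maximal. Let $y$ be its endpoint, and put $E'=d\Phi^w_T(x_*)E(w)$.

Continue $w$ for short times $s_1,\dots,s_r\ge0$ along fields $F_1,\dots,F_r$ from the affine space $V_0+\operatorname{span}\{V_1,\dots,V_m,Z_1,\dots,Z_n\}$. Maximality gives
$$\big((e^{s_1F_1})^*\cdots(e^{s_rF_r})^*V_i\big)(y)\in E'.$$
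Differentiating once in each $s_j$ at $0$ shows that $[F_1,[\dots,[F_r,V_i]\dots]](y)\in E'$. By multilinearity, $E'\supset\mathcal I(y)=T_yM$. So $w$ is regular.

Openness follows from $O\subset\mathcal R$. For connectedness, let $z,z'\in\mathcal R$, and take $G$ from (F) for $z$. Accessibility, (R1), (R2) and the density of controls in $\mathcal C_t$ give a control from $z'$ into $G$. By (F), it can be continued to $z$. The whole trajectory lies in $\mathcal R$.

Finally, let $z\in\mathcal R$, and suppose that $\Phi^{\mathbf w}_t(z)$ exists. Approximate $\mathbf w$ by controls $w_j$. By (R1) and the inverse function theorem, $\Phi^{\mathbf w}_t(z)=\Phi^{w_j}_t(z_j)$ for large $j$, with $z_j\to z$. Eventually $z_j\in\mathcal R$, so $\Phi^{\mathbf w}_t(z)\in\mathcal R$. Each $\Phi^{\mathbf w}_t$ is a diffeomorphism onto its image, and so preserves absolute continuity. Averaging over $\mathbf W$ proves the last assertion. ∎

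The next lemma is Step 1. It is a conditional form of the positivity criterion of Ben Arous and Léandre [3].

**Lemma 8.** *For $z\in\mathcal R$, take $T,G,O$ as in* (F), *and let $\lambda$ be normalized volume on $O$. There is a measurable function $\kappa$ of the observation path on $[0,T]$, with $0\le\kappa\le1/2$ and $\bar{\mathbb E}\kappa(Y)>0$, such that for each $x\in G$,*
$$P^Y_T(x)\ge\kappa(Y)\,\lambda\qquad\text{almost surely}.$$

*Proof.* Let $\phi\ge0$ be measurable. By (R2) and the Cameron–Martin theorem, for each $\xi\in\mathbb B$,
$$\bar{\mathbb E}^x\phi(Y,X_T)=\bar{\mathbb E}\Big[\phi\big(Y,F(x,\mathbf W,\xi)\big)\exp\Big(-\int_0^T\dot e_\xi\cdot dB-\frac12\int_0^T|\dot e_\xi|^2dt\Big)\Big].$$
On $\{\mathbf W\in\mathcal U\}$ the path $B$ is uniformly bounded. Integration by parts then bounds the exponential below by a positive constant, uniformly in $\xi\in\mathbb B$.

Restrict to this event, average over $\xi\in\mathbb B$, and change variables using (F). For some $c\in(0,1/2]$ independent of $x\in G$, we obtain
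$$\bar{\mathbb E}^x\phi(Y,X_T)\ge c\,\bar{\mathbb E}\Big[1_{\mathcal U}(\mathbf W)\int\phi(Y,y)\,\lambda(dy)\Big].$$
Take $\kappa(Y)=c\,\bar{\mathbb P}(\mathbf W\in\mathcal U\mid Y)$. Its mean is positive by (R3). ∎

**Lemma 9.** *There is a probability measure $\lambda\ll\mathrm{vol}$, carried by $\mathcal R$, with the following property. For every compact $K$ there are $t,c>0$ such that $\bar P_t(x,\cdot)\ge c\lambda$ for all $x\in K$.*

*Proof.* Take $T,G,\lambda$ from Lemma 8 for some $z\in\mathcal R$. Then $\bar P_T(x,\cdot)\ge c_0\lambda$ for $x\in G$, with $c_0>0$.

By accessibility and lower semicontinuity, $\lambda\bar P_s(G)>0$ for all $s$ in some interval. The set of $t$ for which $\lambda\bar P_t$ dominates a positive multiple of $\lambda$ therefore contains an interval. This set is closed under addition, so it contains all large $t$.

Each $x\in K$ has a neighbourhood on which $\bar P_s(\cdot,G)$ is bounded below by a positive constant, for some $s=s(x)$. On that neighbourhood $\bar P_{s+T}$ dominates a fixed positive multiple of $\lambda$. Hence so does $\bar P_t$, for each sufficiently large $t$. A finite subcover of $K$ completes the proof. ∎

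**Lemma 10.** *In the setting of Lemma 8, $(\lambda\otimes\lambda)(D)=0$.*

*Proof.* For $x,x'\in G$, write
$$P^Y_T(x)=\kappa\lambda+(1-\kappa)N,\qquad P^Y_T(x')=\kappa\lambda+(1-\kappa)N',$$
where $\kappa=\kappa(Y)$ and $N,N'$ are random probability measures. Couple the two $\lambda$-components on the diagonal and the remainders independently. Then (11) gives

$$D(x,x')\le\bar{\mathbb E}\big[(1-\kappa)(N\otimes N')(D)\big].\tag{13}$$

For the two-point motion started at $(x,x')$, on the other hand,
$$\bar{\mathbb E}D(X_T,X'_T)=\bar{\mathbb E}\Big[\kappa^2(\lambda\otimes\lambda)(D)+\kappa(1-\kappa)(N\otimes\lambda+\lambda\otimes N')(D)+(1-\kappa)^2(N\otimes N')(D)\Big].$$
The triangle inequality gives $(N\otimes\lambda+\lambda\otimes N')(D)\ge(N\otimes N')(D)$. Together with (13), this yields

$$\bar{\mathbb E}D(X_T,X'_T)\ge D(x,x')+\bar{\mathbb E}[\kappa^2]\,(\lambda\otimes\lambda)(D)\,1_G(x)1_G(x').\tag{14}$$

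For pairs outside $G\times G$, inequality (14) is (11) with the product coupling. So it holds for all $x,x'$.

Now start the two-point motion from $\bar\pi\otimes\bar\pi$. Given $Y$, the variables $X_t$ and $X'_t$ are independent and identically distributed. By Jensen's inequality and invariance,
$$\bar{\mathbb P}(X_t\in G,\ X'_t\in G)\ge\bar\pi(G)^2.$$
Accessibility gives
$$\bar\pi(G)=\int_M\int_0^\infty e^{-t}\bar P_t(x,G)\,dt\,\bar\pi(dx)>0.$$
Applying (14) successively at the times $0,T,\dots,(j-1)T$, we find
$$1\ge\bar{\mathbb E}D(X_{jT},X'_{jT})\ge j\,\bar{\mathbb E}[\kappa^2]\,\bar\pi(G)^2\,(\lambda\otimes\lambda)(D).$$
This holds for every $j$, so $(\lambda\otimes\lambda)(D)=0$. ∎
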